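\documentclass[a4paper,10pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\Gf}{\Gamma_{\mathrm{fin}}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ree}{Re}
\DeclareMathOperator{\res}{res}

\begin{document}

\title[The free boundary in the parabolic Signorini problem]{Measure and smooth structure of the free boundary in the parabolic Signorini problem}
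\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the whole free boundary in the parabolic Signorini problem in $\R^n\times\R$ with smooth data, with no restriction on the frequency and no monotonicity in time. We prove that the set of free boundary points of finite order has locally finite $n$-dimensional parabolic Minkowski content. Outside a subset of parabolic dimension at most $n-1$, the blow-up is unique, the solution has expansions of every order, and this set is covered by countably many $C^\infty$ hypersurfaces of the thin space-time. Both exponents are sharp. For generic initial and boundary data, the non-regular free boundary points have parabolic dimension at most $n-1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the size and the regularity of the entire free boundary in the parabolic Signorini problem. Let $n\geq2$ and let $u$ solve
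\begin{equation}\label{eq:main}
\begin{split}
\HH u:=\p_tu-\Delta u=f&\quad\text{in }Q_1^+,\\
u\geq\psi,\quad \p_nu\leq0,\quad (u-\psi)\p_nu=0&\quad\text{on }Q_1'.
\end{split}
\end{equation}
We write $X=(x,t)$ and $x=(y,x_{n-1},x_n)$ with $y\in\R^{n-2}$. Distances in space-time are measured by $\|X\|:=\max\{|x|,|t|^{1/2}\}$, and the open balls $Q_r(X)$ of this metric are called cylinders. We put $\Pi:=\{x_n=0\}$, $Q_r^+:=Q_r\cap\{x_n>0\}$ and $Q_r':=Q_r\cap\Pi$. Our standing assumptions are:
\begin{itemize}
\item[(A)] $f\in C^\infty(Q_1^+\cup Q_1')$ and $\psi\in C^\infty(Q_1')$.
\item[(B)] In $Q_1^+\cup Q_1'$, the functions $u,\nabla u$ are continuous and $\p_tu,D^2u$ are locally square integrable.
\end{itemize}
Solutions of the associated variational inequality satisfy (B). Moreover, if $\psi=0$ and $f$ is merely bounded, there are $\alpha,C>0$ depending on $n$ such that
\begin{equation}\label{eq:AU}
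\|u\|_{C^{1+\alpha,(1+\alpha)/2}(Q_{1/2}^+)}\leq C\big(\|u\|_{L^\infty(Q_1^+)}+\|f\|_{L^\infty(Q_1^+)}\big).
\end{equation}
For both facts see \cite{AU} and \cite[Chapter 3]{DGPT}.

We work with the extended free boundary
\[
\Gamma:=\{X\in Q_1':\ u(X)=\psi(X),\ \p_nu(X)=0\},
\]
which contains the boundary of the contact set $\{u=\psi\}$ in $Q_1'$. By solving the Cauchy problem as a formal series in $x_n$ and applying Borel's lemma, we find a smooth $\Psi$ such that $\Psi=\psi$ and $\p_n\Psi=0$ on $Q_1'$, and $\HH\Psi-f$ vanishes to infinite order on $Q_1'$. Let $\Gamma_\infty$ be the set of points of $\Gamma$ at which $u-\Psi$ vanishes to infinite order, and let
\[
\Gf:=\Gamma\setminus\Gamma_\infty .
\]
For smooth obstacles $\Gamma_\infty$ can be any closed set, as one sees by taking $u=f=0$ and $\psi\leq0$. Thus $\Gf$ is the part of $\Gamma$ on which a structure theorem can hold. Each $X\in\Gf$ has a frequency $\kappa(X)\in(1,\infty)$, which is the order of vanishing of $u-\Psi$ at $X$; see Section \ref{sec:freq}.

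\subsection{Main results}
We denote by $\mathcal P^s$ and $\dim_{\mathcal P}$ the Hausdorff measure and dimension for the parabolic distance, and by $S_t$ the slice of a set $S$ at time $t$. A smoothly moving hypersurface of $\R^{n-1}$ has parabolic dimension $n$. Our first theorem says that the free boundary is never larger than this.

\begin{thm}\label{thm:measure}
Let $u$ solve \eqref{eq:main} and assume (A), (B). Then $\Gf$ is relatively open in $\Gamma$, and for every compact $K\subset\Gf$ there is $C$ such that
\[
\big|\{X\in\R^{n+1}:\ \dist(X,K)<r\}\big|\leq Cr^2\quad\text{for all }r\in(0,1).
\]
In particular $\mathcal P^n(K)<\infty$ and $\int\mathcal H^{n-2}(K_t)\,dt<\infty$.

If $f$ and $\psi$ are real analytic, $\Gamma_\infty$ is a union of entire time slices of $Q_1'$. If $f=\psi=0$, then $u(\cdot,t)\equiv0$ at the corresponding times.
\end{thm}

The homogeneous solutions of degree $\kappa>1$ of the stationary problem in the plane are, up to reflection, the positive multiples of
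\[
\varphi_\kappa(x):=\Ree\big(\omega\,(x_{n-1}+i|x_n|)^\kappa\big),\qquad \kappa\in\KK:=\{2m-\tfrac12,\ 2m,\ 2m+1:\ m=1,2,\dots\},
\]
where $\omega=i$ if $\kappa$ is an odd integer and $\omega=1$ otherwise (cf. \cite[Proposition A.1]{FoS}). We need curved versions of these functions. Given a polynomial $g(y,t)$, let $d(\cdot,t)$ be the signed distance in $\R^{n-1}$ from the graph $\{x_{n-1}=g(y,t)\}$, positive above it. For a polynomial $P$ with real coefficients set
\begin{equation}\label{eq:profile}
A[g,P]:=\Ree\big(\omega\,z^\kappa P(y,t,z,\bar z)\big),\qquad z:=d+i|x_n|.
\end{equation}
We call $A[g,P]$ a \emph{profile} and $\{z=0\}$ its \emph{edge}. The group $\mathrm O(n-1)$ acts on the variables $(y,x_{n-1})$.

\begin{thm}\label{thm:smooth}
Let $u$ solve \eqref{eq:main} and assume (A), (B). There is a set $\Sigma\subset\Gf$ with $\dim_{\mathcal P}\Sigma\leq n-1$ such that the following holds.
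\begin{itemize}
\item[(i)] At every $X\in\Gf\setminus\Sigma$ the frequency $\kappa$ belongs to $\KK$. For every $\ell\geq1$ there are $O\in\mathrm O(n-1)$ and polynomials $g,P$ with $g(0)=0$, $\nabla_yg(0)=0$ and $P(0)>0$ such that
\begin{equation}\label{eq:expansion}
(u-\Psi)(X+OY)=A[g,P](Y)+\OO(\|Y\|^{\kappa+\ell}).
\end{equation}
In particular, the blow-up at $X$ is unique, stationary and two-dimensional.
\item[(ii)] $\Gf\setminus\Sigma$ is covered by countably many hypersurfaces of $\Pi$, each of which is, after a spatial rotation, a graph $x_{n-1}=g(y,t)$ with $g\in C^\infty$.
\end{itemize}
\end{thm}

Recall that $\int^*\mathcal H^{s-2}(S_t)\,dt\leq C\mathcal P^s(S)$ for $s\geq2$. Hence for almost every $t$ the slice $(\Gf)_t$ has locally finite $\mathcal H^{n-2}$ measure, and it is covered by countably many smooth $(n-2)$-manifolds up to a set of dimension at most $n-3$ (empty if $n=2$).

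The expansions also imply that large sets of points with frequency above $3/2$ disappear under perturbation of the data.

\begin{thm}\label{thm:generic}
Let $u_\lambda$, $\lambda\in[0,1]$, solve \eqref{eq:main} with the same $f$ and $\psi$, and assume (A), (B). Suppose that for some $c>0$
\begin{equation}\label{eq:family}
u_{\lambda'}-u_\lambda\geq c(\lambda'-\lambda)x_n\quad\text{in }Q_1^+\quad\text{whenever }\lambda<\lambda'.
\end{equation}
Then, for all $\lambda$ outside a set of Hausdorff dimension zero, the points of $\Gamma(u_\lambda)$ which do not have frequency $3/2$, including those of infinite order, form a set of parabolic dimension at most $n-1$.
\end{thm}

By the maximum principle, \eqref{eq:family} holds if $u_\lambda$ is obtained by adding $\lambda$ to the initial and lateral data.

\begin{rmk}\label{rmk:sharp}
The following examples, with $f=\psi=0$, show that the statements are optimal.

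(i) The solutions $\varphi_\kappa$ show that the exponent in Theorem \ref{thm:measure} is sharp, and that each $\kappa\in\KK$ can occur on a set of positive $\mathcal P^n$ measure.

(ii) Let $u=x_n^3+6tx_n$ for $t\leq0$ and $u=e^{t\Delta}|x_n|^3$ for $t>0$. Then $\Gamma=\Sigma=Q_1'\cap\{t=0\}$ has dimension $n-1$. So the bound in Theorem \ref{thm:smooth} is attained, and exceptional times must be allowed in the statements about slices. The time translates of $u$ satisfy \eqref{eq:family}, so the bound in Theorem \ref{thm:generic} is attained too.

(iii) Let $b\geq0$ be a Gevrey function of order $3/2$ whose zero set $F$ is a Cantor set of positive measure. The solution $u=x_{n-1}^2-x_n^2+\sum_jb^{(j)}(t)x_n^{2j}/(2j)!$ has $\Gamma=\Gf=\{x_{n-1}=x_n=0,\ t\in F\}$. This set has positive $\mathcal P^n$ measure and is nowhere a hypersurface of $\Pi$. Thus the covering in Theorem \ref{thm:smooth} (ii) cannot be improved to a local equality.
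\end{rmk}

\subsection{Main ideas of the proof}
For $\kappa>3/2$ the linearization at $\varphi_\kappa$ has neutral and unstable modes which do not come from symmetries, and these obstruct an unconditional power decay. Their coefficients are functions on the edge. We show that these functions vanish wherever the frequency of $u$ stays close to $\kappa$. If such points do not cluster near an algebraic hypersurface of the edge, the bad modes are negligible. The distance from $u$ to the profiles of order $k$ then improves by a factor $\rho^k$ in passing from scale $r$ to scale $\rho r$ (Proposition \ref{prop:decay}). This conditional estimate replaces the epiperimetric inequality.

Using points of high density to control Jacobi fields is an idea of Simon \cite{Sim}. The alternative between a positive density of decay scales and a drop in dimension comes from Figalli, Ros-Oton and Serra \cite{FRS} and from Franceschini and Serra \cite{FrS}. Our profiles are related to the slit domain expansions of \cite{DS} and to the Ansatz of \cite{FZ}. Two features are particular to our argument. First, $k$ is arbitrary, so any positive density of decay scales gives expansions of every order, and a trivial bound suffices at the other scales. Second, Proposition \ref{prop:decay} also applies to points whose frequency is controlled only down to a scale at which the free boundary tilts. Together with an induction on the frequency as in \cite{NV,FoS}, this yields the measure estimate without any Reifenberg theorem.

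\subsection{Known results}
Danielli, Garofalo, Petrosyan and To \cite{DGPT} proved the optimal spatial regularity of solutions and classified free boundary points by means of Poon's frequency \cite{Poon}. The points of frequency $3/2$, called regular, form a relatively open $C^{1,\alpha}$ hypersurface \cite{DGPT,PZ}, which is $C^\infty$ if $f=\psi=0$ \cite{BSZ}. So the exceptional set in Theorem \ref{thm:generic} is closed, and the free boundary has this regularity outside it. Points of even frequency lie on countably many $C^1$ manifolds \cite{DGPT}. Shi \cite{Shi} treated the frequencies $3/2$ and $2m$ by parabolic epiperimetric inequalities. She also pointed out how far the parabolic theory lagged behind the fine elliptic results, which is the starting point of this paper.

Recently Carducci, Colombo and Torres-Latorre \cite{CCT} proved uniqueness of blow-ups at odd frequencies. For solutions with $\p_tu>0$, where only the frequencies $3/2$, $2$ and $3$ occur, they bounded the parabolic dimension of the non-regular set by $n-1$, described its structure, and proved regularity at almost every time for $n\leq4$, improving on \cite{FR}. For that class their description is finer than ours. For general solutions we know of no earlier measure estimate or rectifiability theorem for the whole free boundary, and of no uniqueness result at the frequencies $7/2,11/2,\dots$.

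In the elliptic problem, the Minkowski estimate and rectifiability are due to Focardi and Spadaro \cite{FoS,FoS2}; see also \cite{KW}. For the zero obstacle, Franceschini and Serra \cite{FrS} obtained \eqref{eq:expansion} with $\ell=1$, and a covering by $C^{1,1}$ manifolds outside a set of dimension $n-3$. They raised the question of a $C^\infty$ covering, which is the stationary case of Theorem \ref{thm:smooth}. For nodal and singular sets of linear parabolic equations, Minkowski estimates were proved by Hallgren, Koirala and Ma \cite{HKM}.

Section \ref{sec:freq} collects the consequences of the frequency formula, and Section \ref{sec:decay} contains the decay estimate. We deduce Theorems \ref{thm:measure} and \ref{thm:smooth} in Section \ref{sec:cons}, and Theorem \ref{thm:generic} in Section \ref{sec:pert}. The linearized problem is treated in the appendix.

\section{Self-similar coordinates and frequency}\label{sec:freq}
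From now on we replace $u$ by $u-\Psi$ and extend all functions evenly in $x_n$. Thus $\psi=0$ and, locally uniformly,
\begin{equation}\label{eq:flat}
|f|\leq C_m|x_n|^m\quad\text{for every }m.
\end{equation}
By a \emph{solution} we mean a function which is continuous up to $\Pi$ from above, together with its gradient, and satisfies \eqref{eq:main} with zero obstacle and a locally bounded right-hand side. We use the notation
\[
\DD_r(x,t):=(rx,r^2t),\qquad u_{X,r,O}(Y):=u(X+\DD_rOY),\qquad L:=\{x_{n-1}=x_n=0\}.
\]
In the degree of a polynomial and in the order of a derivative, $t$ counts twice.

\begin{lemma}\label{lem:comp}
If $v_1,v_2$ are solutions with right-hand sides $f_1,f_2$, then $\HH|v_1-v_2|\leq|f_1-f_2|$ in distributions, also across $\Pi$. Consequently
\begin{equation}\label{eq:mean}
\sup_{Q_r}|v_1-v_2|\leq Cr^{-n-2}\int_{Q_{2r}}|v_1-v_2|+Cr^2\sup_{Q_{2r}}|f_1-f_2|.
\end{equation}
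\end{lemma}
\begin{proof}
$\HH v_i-f_i$ is a nonnegative measure supported in $\Pi\cap\{v_i=0\}$. For $i=1$ it vanishes in the open set $\{v_1>v_2\}$. Hence $\HH(v_1-v_2-\eps)^+\leq|f_1-f_2|\chi_{\{v_1>v_2\}}$ for $\eps>0$. Let $\eps\to0$ and add the inequality with the indices exchanged. The local maximum principle gives \eqref{eq:mean}.
\end{proof}

Fix $X_0=(x_0,t_0)\in\Gamma$ and $R_*>0$ with $\overline{Q_{5R_*}(X_0)}\subset Q_1$. Let $\zeta(x)\geq0$ be a smooth cut-off, radial about $x_0$, equal to $1$ in $B_{3R_*}(x_0)$ and supported in $B_{4R_*}(x_0)$. Then $\bar u:=\zeta u$ is a bounded solution in a strip. Its right-hand side $\bar f$ is bounded and equals $f$ where $|x-x_0|<3R_*$. For $X=(x,t)\in Q'_{R_*}(X_0)$ and $r=e^{-\tau}\leq R_*$ put
\[
v(\xi,\tau):=\bar u(x+r\xi,t-r^2),\qquad F(\xi,\tau):=2r^2\bar f(x+r\xi,t-r^2).
\]
Let $\|\cdot\|_\mu$ and $\langle\cdot,\cdot\rangle$ refer to $L^2(\R^n_+,e^{-|\xi|^2/4}d\xi)$, and define
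\[
h_X(r):=\|v\|_\mu,\qquad N_X(r):=2\|\nabla v\|_\mu^2/\|v\|_\mu^2,\qquad \Phi_X(r):=N_X(r)+r^2 .
\]
For every $m$ we have, uniformly in $X$,
\begin{equation}\label{eq:sup}
\|F\|_\mu\leq C_mr^m,\qquad \sup_{Q_{r/2}(X)}|\bar u|\leq Ch_X(r)+C_mr^m .
\end{equation}
The first bound follows from \eqref{eq:flat}. For the second, use Lemma \ref{lem:comp} to compare $|\bar u|$ with the heat flow starting from $|\bar u(\cdot,t-r^2)|$ with source $|\bar f|$, and apply the Cauchy--Schwarz inequality. This is possible because the elapsed time lies between $3r^2/4$ and $5r^2/4$.

The next lemma is a form of the Almgren--Poon formula \cite{Poon,DGPT}. We derive it from the gradient flow structure used in \cite{Shi}.

\begin{lemma}\label{lem:poon}
Where $h=h_X>0$, put $w:=v/h$ and $b:=\|F\|_\mu/h$. Then $h$ and $N$ are locally absolutely continuous there, and
\[
|\p_\tau\log h+N|\leq b,\qquad \p_\tau N\leq-\|\p_\tau w\|_\mu^2+b^2 .
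\]
\end{lemma}
\begin{proof}
We have $\p_\tau v+\mathcal Gv=F$ with $\mathcal Gv:=-2\Delta v+\xi\cdot\nabla v$. Let $\mathcal J(v):=\|\nabla v\|_\mu^2$ if $v\geq0$ on $\{\xi_n=0\}$, and $\mathcal J(v):=+\infty$ otherwise. Integration by parts and the Signorini conditions show that $\mathcal Gv\in\p\mathcal J(v)$ and $\langle\mathcal Gv,v\rangle=2\mathcal J(v)$. The first inequality follows. By (B), $\p_\tau v$ and $\mathcal Gv$ are locally square integrable in $\tau$. The chain rule for convex functionals \cite[Lemme 3.3]{Bre} therefore shows that $\mathcal J(v)$ is absolutely continuous, with derivative $\langle\mathcal Gv,\p_\tau v\rangle$. If $F^\perp$ is the component of $F$ orthogonal to $v$, then $\p_\tau w=F^\perp/h-(\mathcal Gw-Nw)$. Hence
\[
\p_\tau N=2\langle\mathcal Gw-Nw,\p_\tau w\rangle=-2\|\p_\tau w\|_\mu^2+2\langle F^\perp/h,\p_\tau w\rangle\leq-\|\p_\tau w\|_\mu^2+b^2.\qedhere
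\]
\end{proof}

\begin{lemma}\label{lem:uniform}
Let $X_0\in\Gf$. There are $M\geq3$, $r_0\in(0,\frac12)$ and a compact neighborhood $\mathcal U$ of $X_0$ in $\Pi$ such that for $X\in\mathcal U$ and $0<r\leq s\leq r_0$
\begin{gather}
h_X(r)\geq r^M,\qquad h_X(s)\leq(s/r)^Mh_X(r),\qquad \Phi_X(r)\leq M,\label{eq:doubling}\\
\p_\tau\Phi_X\leq-\|\p_\tau w\|_\mu^2,\qquad |r\p_r\log h_X(r)-\Phi_X(r)|\leq2r.\label{eq:mono}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:sup}, $e^{m\tau}h_{X_0}(e^{-\tau})$ is unbounded for some $m\geq0$. So there are arbitrarily large $\tau_0$ at which this function exceeds $1$ and has positive derivative. Let $M:=m+3$, and take $r_0=e^{-\tau_0}$ so small that $\|F\|_\mu\leq r^{M+1}$ for $r\leq r_0$. Then $h_X(r_0)>r_0^m$ and $N_X(r_0)<m+1$ for $X=X_0$, and by continuity for $X$ in a neighborhood $\mathcal U$. On any interval $[r_1,r_0]$ on which $h_X\geq r^M$ we have $b\leq r$. Lemma \ref{lem:poon} then gives $N_X\leq m+2$ and $r\p_r\log h_X\leq M$, whence $h_X(r)\geq(r/r_0)^Mr_0^m>r^M$. By continuity these bounds hold on $(0,r_0]$, and the claims follow.
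\end{proof}

\begin{cor}\label{cor:open}
$\Gf$ is open in $\Gamma$, and the last two assertions of Theorem \ref{thm:measure} hold.
\end{cor}
\begin{proof}
At a point of infinite order $h_X(r)=\OO(r^m)$ for all $m$. So $\Gamma\cap\mathcal U\subset\Gf$.

For analytic data, the Cauchy--Kovalevskaya theorem lets us choose $\Psi$ and $R_*$ so that $f=0$ in $Q_{5R_*}(X_0)$. We argue in the spirit of \cite{EFV}. If $u(\cdot,t_0)\not\equiv0$ in $B_{R_*}(x_0)$, then for small $r$
\[
h_{X_0}(r)^2\geq cr^{-n}e^{-R_*^2/4r^2},\qquad\|F\|_\mu^2\leq Cr^{-n}e^{-9R_*^2/4r^2}.
\]
Thus $b\leq r$, the frequency is bounded, and $X_0\in\Gf$. Conversely, if $u(\cdot,t_0)$ vanishes near $x_0$, then $h_{(x_0,t_0+r^2)}(r)$ is exponentially small, and $X_0\in\Gamma_\infty$ by \eqref{eq:doubling}. It follows that each slice of $\Gamma_\infty$ is open and closed in the corresponding slice of $Q_1'$. For $f=\psi=0$ we conclude by the spatial analyticity of caloric functions.
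\end{proof}

Until the end of Section \ref{sec:cons} we fix $X_0\in\Gf$ and put $\Gamma_0:=\Gamma\cap\mathcal U$. Constants may depend on $u$ and $\mathcal U$, and only the finitely many $\kappa\in\KK$ with $\kappa\leq M$ are considered. By \eqref{eq:mono}, $\Phi_X$ is nondecreasing in $r$, and
\begin{equation}\label{eq:index}
\Phi_X(r/2)-2r\leq\log_2\frac{h_X(r)}{h_X(r/2)}\leq\Phi_X(r)+2r .
\end{equation}
The \emph{frequency} is $\kappa(X):=\Phi_X(0):=\lim_{r\to0}\Phi_X(r)$. We have $h_X(r)=r^{\kappa(X)+o(1)}$. Since $u$ and $\nabla u$ vanish on $\Gamma$, \eqref{eq:AU} gives $\kappa(X)\geq1+\alpha$ on $\Gamma_0$.

For $\eps\leq r_0$ and $0\leq\sigma\leq r$, we say that $X\in\Gamma_0$ is \emph{$\eps$-pinched on $[\sigma,r]$} if
\[
r\leq\eps^2\qquad\text{and}\qquad\Phi_X(r/\eps)-\Phi_X(\eps\sigma)\leq\eps .
\]
If $\sigma=r$ we say \emph{$\eps$-pinched at $r$}. The property passes to subintervals and to larger $\eps$.

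\begin{lemma}\label{lem:compact}
Let $X_j\in\Gamma_0$, $O_j\in\mathrm O(n-1)$, $r_j\to0$ and $\eps_j\to0$. Along a subsequence, $u_j:=u_{X_j,r_j,O_j}/h_{X_j}(r_j)$ converges locally uniformly, together with its gradient, to a solution $U\not\equiv0$ in $\R^{n+1}$ with zero right-hand side. Let $Y_j\in\Gamma_0$ be points whose rescalings converge to $Y$.
\begin{itemize}
\item[(i)] For each $s>0$, $h_{Y_j}(sr_j)/h_{X_j}(r_j)\to\|U(Y+\DD_s(\cdot,-1))\|_\mu$.
\item[(ii)] If $Y_j$ is $\eps_j$-pinched at $r_j$, then $U$ is parabolically homogeneous about $Y$, and $\Phi_{Y_j}(r_j)$ converges to its degree.
\item[(iii)] Suppose that $X_j$ is $\eps_j$-pinched at $r_j$ and that $\lambda_ju_j\to\varphi_\kappa$ uniformly in $Q_1$, where $\lambda_j>0$. Then $\lambda_j\to\|\varphi_\kappa\|_\mu$ and $U=\varphi_\kappa/\|\varphi_\kappa\|_\mu$, and the rescaled free boundaries accumulate only on $L$.
\end{itemize}
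\end{lemma}
\begin{proof}
The rescalings of $\bar u$ are bounded by $C(1+\|X\|)^M$. For $r_j\|X\|<r_0/2$ this follows from \eqref{eq:sup} and \eqref{eq:doubling}. Otherwise it follows from the boundedness of $\bar u$ and $h_{X_j}(r_j)\geq r_j^M$. The right-hand sides tend to zero locally uniformly by \eqref{eq:flat}. So \eqref{eq:AU} gives the convergence, and dominated convergence gives (i). In particular $\|U(\cdot,-1)\|_\mu=1$.

For (ii), let $\kappa$ be a limit point of $\Phi_{Y_j}(r_j)$ and fix $s>0$. By \eqref{eq:mono}, the function $w$ centered at $Y_j$ changes by at most $(\eps_j|\log s|)^{1/2}$ between the scales $r_j$ and $sr_j$, and $h_{Y_j}(sr_j)/h_{Y_j}(r_j)\to s^\kappa$ along a subsequence. Hence $U(Y+\DD_sX)=s^\kappa U(Y+X)$ for $t<0$. Both sides are solutions of polynomial growth, so Lemma \ref{lem:comp} and the maximum principle extend the identity to all $t$. The degree is determined by the growth of $U$ at infinity, so it depends neither on the limit point nor on $Y$.

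In (iii), $U$ is homogeneous about $0$ and thus nonzero in $Q_1$. This gives the first two claims. The last one holds because $\nabla\varphi_\kappa\neq0$ outside $L$.
\end{proof}

We now quantify what it means for a set to look more than $(n-1)$-dimensional. Given an integer $k\geq0$, fix $\Theta=\Theta(n,M,k)\geq1$ such that, for every $\eta\in(0,1)$, the intersection of $\overline{Q_1}$ with any of the following sets can be covered by $\Theta\eta^{1-n}$ cylinders of radius $\eta$:
\begin{itemize}
\item[(a)] $\Pi\cap\{t=0\}$, or $V\times\R$ for a spatial subspace $V$ with $\dim V\leq n-3$;
\item[(b)] the zero set in $L$ of a nonzero polynomial $q(y,t)$ of degree at most $M+k$.
\end{itemize}
For (b), note that by \cite{Won} the Euclidean $\eta$-neighborhood of the zero set has measure at most $C(n,M,k)\eta$ in $L\cap Q_2$, while a cylinder of radius $\eta/2$ in $L$ has measure $c\eta^n$.

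Once $k$ and $\eta$ are chosen, we call a set $S$ \emph{thin in $Q_r(X)$} if $S\cap Q_r(X)$ can be covered by $\Theta\eta^{1-n}$ cylinders of radius $\eta r$, and \emph{thick} otherwise. Since cylinders are open, a Hausdorff limit of sets which admit no such cover admits none either.

\begin{lemma}\label{lem:flat}
Given $k$, $\eta$ and $\delta>0$, the following holds for all sufficiently small $\eps$.
\begin{itemize}
\item[(i)] Let $X\in S\subset\Gamma_0$. Suppose that $S$ is thick in $Q_r(X)$ and that all points of $S\cap Q_r(X)$ are $\eps$-pinched at $r$. Then there are $\kappa\in\KK$ with $|\kappa-\Phi_X(r)|\leq\delta$ and $O\in\mathrm O(n-1)$ such that, with $ar^\kappa:=h_X(r)/\|\varphi_\kappa\|_\mu$,
\[
\sup_{Q_1}\Big|\frac{u_{Y,r,O}}{ar^\kappa}-\varphi_\kappa\Big|\leq\delta\quad\text{for all }Y\in S\cap Q_r(X).
\]
\item[(ii)] Suppose that $X$ is $\eps$-pinched at $r$ and that a positive multiple of $u_{X,r,O}$ is within $\eps$ of $\varphi_\kappa$ in $Q_1$. Then $\Gamma\cap Q_{3r}(X)$ lies within distance $\delta r$ of $X+OL$.
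\item[(iii)] If $X,Y\in\Gamma_0$, $r\leq\eps$ and $\|X-Y\|\leq\eps r$, then $\Phi_Y(r/2)\leq\Phi_X(r)+\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
In each case we take counterexamples with $\eps_j\to0$ and apply Lemma \ref{lem:compact}. Part (ii) follows from Lemma \ref{lem:compact} (iii). Part (iii) follows from Lemma \ref{lem:compact} (i), \eqref{eq:doubling} and \eqref{eq:index}.

For (i), let $Z$ be a Hausdorff limit of the rescaled sets $S_j\cap Q_{r_j}(X_j)$. Then $U$ is homogeneous of one degree $\kappa>1$ about $0$ and about every $Y\in Z$. Composing two dilations, we see that $U$ is invariant under translation by $Y-\DD_sY$ for all $s>0$. The translations in $\Pi$ which preserve $U$ form a closed group. Its identity component is a dilation invariant subspace, and it contains $Z$. By (a), it has the form $V\times\R$ with $\dim V\geq n-2$. So $U$ is stationary and two-dimensional, and equals $\varphi_\kappa/\|\varphi_\kappa\|_\mu$ after a rotation. As $U$ is invariant under translation by the points of $Z$, the conclusion holds for large $j$.
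\end{proof}

\section{A conditional decay estimate}\label{sec:decay}
In this section we fix $k\geq0$ and $\kappa\in\KK$, and write $\varphi=\varphi_\kappa$.

\subsection{Profiles of order $k$}
Let $\mathcal V$ be the space of pairs $p=(g,\gamma)$ of real polynomials $g(y,t)$ and $\gamma(y,t,z)$ with
\[
\deg g\leq k+1,\quad g(0)=0,\quad\nabla_yg(0)=0,\qquad\deg\gamma\leq k,\quad\gamma(0)=0 .
\]
Let $|p|$ be the Euclidean norm of the coefficients, and put $p_\lambda:=\big(\lambda^{-1}g(\lambda y,\lambda^2t),\gamma(\lambda y,\lambda^2t,\lambda z)\big)$. This rescaling multiplies each coefficient by $\lambda^m$ for some $m\geq1$, which we call its \emph{weight}. For $k=0$ we have $\mathcal V=\{0\}$.

When $z=x_{n-1}+i|x_n|$, the functions
\begin{equation}\label{eq:W}
W_\nu[q]:=\sum_{l\geq0}\frac{(\p_t-\Delta_y)^lq}{4^l\,l!\,(\nu+1)\cdots(\nu+l)}\,z^{\nu+l}\bar z^l
\end{equation}
are caloric in $\{x_n>0\}$ for every polynomial $q(y,t)$ and every $\nu\geq0$.

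\begin{lemma}\label{lem:profile}
For small $p\in\mathcal V$ there is a polynomial $P_p$ of degree at most $k$, depending smoothly on $p$, with $P_0\equiv1$ and $P_p(0)=1$, such that $A_p:=A[g,P_p]$ has the following properties.
\begin{itemize}
\item[(i)] $A_p$ is a solution in $Q_3$ with right-hand side $\Ree(\omega z^{\kappa-1}\mathcal R_p)$, and $A_p\circ\DD_\lambda=\lambda^\kappa A_{p_\lambda}$ for $\lambda\leq1$.
\item[(ii)] The residual $\res(p):=\sup_{X\in Q_3^+}\|X\|^{-k}|\mathcal R_p(X)|$ satisfies $\res(0)=0$ and
\[
\res(p_\lambda)\leq\lambda^{k+1}\res(p),\qquad|\res(p)-\res(p')|\leq C(|p|+|p'|)|p-p'| .
\]
\item[(iii)] The map $(a,O,p)\mapsto aA_p\circ O^{-1}\in C^0(\overline{Q_2})$ is $C^1$. The range of its differential at $(1,\mathrm{Id},0)$ contains all functions
\begin{equation}\label{eq:tangent}
\sum_{\nu=\kappa-1}^{\kappa+k}\Ree\big(\omega W_\nu[q_\nu]\big),\qquad\deg q_\nu\leq\kappa+k-\nu,\quad q_{\kappa-1}(0)=0 .
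\end{equation}
\end{itemize}
\end{lemma}
\begin{proof}
For small $g$, the function $d$ is smooth in $(X,g)$ on $Q_4$, and $(y,d,x_n,t)$ are coordinates. Since $|\nabla d|=1$, in these coordinates
\[
\HH=\p_t-\Delta_y-4\p_z\p_{\bar z}+B(\p_z+\p_{\bar z}),\qquad B:=(\HH d)-2\nabla_yd\cdot\nabla_y .
\]
Hence $\HH(z^\kappa P)=z^{\kappa-1}\mathcal M_gP$ in $\{x_n>0\}$, where
\[
\mathcal M_gP:=z(\p_t-\Delta_y)P-4(\kappa+z\p_z)\p_{\bar z}P+B(\kappa+z\p_z+z\p_{\bar z})P .
\]
The coefficients of $B$ are real functions of $y$, $t$ and $d=(z+\bar z)/2$. So the Taylor polynomial $T_{k-1}\mathcal M_gP$ of degree $k-1$ at $0$, in the variables $(y,t,z,\bar z)$, has real coefficients. Consider the linear map
\[
P\mapsto\big(P|_{\bar z=0},\ T_{k-1}\mathcal M_gP\big)
\]
on real polynomials of degree at most $k$. Its domain and target have the same dimension. For $g=0$ it is injective. Indeed, if $\bar z^l\tilde P(y,t,z)$, with $l\geq1$, is the lowest term of $P$ in $\bar z$, then the coefficient of $\bar z^{l-1}$ in $T_{k-1}\mathcal M_0P=\mathcal M_0P$ is $-4l(\kappa+z\p_z)\tilde P\neq0$. So the map is invertible for small $g$. We define $P_p$ as the preimage of $(1+\gamma,0)$, and put $\mathcal R_p:=\mathcal M_gP_p$.

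(i) On $\Pi$ we have $z=\bar z=d$, and therefore
\[
A_p=\varphi(d,0)\,P_p,\qquad\p_nA_p=\p_n\varphi(d,0)\,\kappa^{-1}(\kappa+z\p_z-z\p_{\bar z})P_p .
\]
In both products the second factor is real and close to $1$. Thus $A_p$ satisfies the Signorini conditions exactly. Uniqueness of $P_p$ gives the scaling law, and also $\mathcal R_{p_\lambda}=\lambda\mathcal R_p\circ\DD_\lambda$.

(ii) The first inequality follows from the last identity. Let a dot denote the derivative at $p=0$ in the direction $(g,\gamma)$. Then $\dot d=-g$, and
\begin{equation}\label{eq:dot}
\dot A=\Ree\big(\omega(z^\kappa\dot P-\kappa gz^{\kappa-1})\big),\qquad\dot{\mathcal R}=\mathcal M_0\dot P-\kappa(\p_t-\Delta_y)g .
\end{equation}
Thus $\dot{\mathcal R}$ is a polynomial of degree at most $k-1$ with $T_{k-1}\dot{\mathcal R}=0$, so $\dot{\mathcal R}=0$. Also $\mathcal R_0=0$. For every $p$, the derivatives of $\mathcal R_p$ of order less than $k$ vanish at $X=0$, so $|D^2_p\mathcal R_p(X)|\leq C\|X\|^k$. This proves (ii).

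(iii) The map is $C^1$ because $\kappa>1$. By \eqref{eq:dot}, $\dot P$ is the unique polynomial of degree at most $k$ with $\dot P|_{\bar z=0}=\gamma$ for which $z^\kappa\dot P-\kappa gz^{\kappa-1}$ is caloric. Suppose first that $q_\kappa(0)=0$ and $\nabla_yq_{\kappa-1}(0)=0$. Then $\sum W_\nu[q_\nu]$ has this form, with $g=-q_{\kappa-1}/\kappa$ and $\gamma=\sum_{j\geq0}q_{\kappa+j}z^j$. The remaining directions in \eqref{eq:tangent} are $\varphi$ and $y_i\p_{n-1}\varphi$, and they arise by varying $a$ and $O$.
\end{proof}

\subsection{The decay estimate}
We need two notions, both depending on a small parameter $\eps_*$. A triple $(a,O,p)$ with $a>0$ is an \emph{$E$-approximation at $(X,r)$} if
\begin{equation}\label{eq:approx}
|p|\leq\eps_*,\qquad\sup_{Q_1}\Big|\frac{u_{X,r,O}}{ar^\kappa}-A_p\Big|\leq E,\qquad\res(p)+r^{k+1}\leq\eps_*E .
\end{equation}
In this case Lemma \ref{lem:profile} shows that, for $0<\lambda\leq1$,
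\begin{equation}\label{eq:trivial}
(a,O,p_\lambda)\ \text{is a $\lambda^{-\kappa}E$-approximation at }(X,\lambda r).
\end{equation}
A point $Y\in\Gamma_0$ is \emph{$(r,O)$-anchored} if there is $Y'\in\Gamma$ such that, with $\sigma:=\|Y'-Y\|$,
\begin{equation}\label{eq:anchor}
\sigma\leq r,\qquad\dist(Y'-Y,OL)\geq\sigma/4,\qquad Y\text{ is $\eps_*$-pinched on }[\sigma,r].
\end{equation}
We allow $Y'=Y$. So the frequency at $Y$ is almost constant either down to scale zero, or down to a scale at which the free boundary is transversal to $OL$.

\begin{prop}\label{prop:decay}
Given $k\geq0$ and $\eta\in(0,1)$, there are $C_*\geq1$, a number $\rho=\eta^J\leq\frac18$ with $J\in\mathbb N$, and $\eps_*\in(0,\frac1{8C_*})$ such that the following holds. Let $(a,O,p)$ be an $E$-approximation at $(X,r)$ with $E\leq\eps_*$. Suppose that $X$ belongs to a set $S$ of $(r,O)$-anchored points which is thick in $Q_{\rho r}(X)$. Then there is $(a',O',p')$ with
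\[
|a'/a-1|+|O'-O|+|p'-p|\leq C_*E
\]
such that $(a',O',p'_\rho)$ is a $\frac12\rho^kE$-approximation at $(X,\rho r)$.
\end{prop}

\begin{proof}
The constants $C_*$ and $\rho$ are chosen in step (iv) and depend only on $n,M,k,\eta$. Suppose that the statement fails for a sequence $\eps_*=\eps_j\to0$. We index the counterexamples by $j$, take $\kappa$ independent of $j$, and pass to subsequences freely.

\smallskip
\emph{(i) Linearization.} Let $v_j:=u_{X_j,r_j,O_j}/(a_jr_j^\kappa)$ and $A_j:=A_{p_j}$. By Lemma \ref{lem:compact} (iii), $v_j\to\varphi$ locally uniformly together with the gradient, and $a_jr_j^\kappa\geq cr_j^M$. By \eqref{eq:flat} and \eqref{eq:approx}, for large $j$
\begin{equation}\label{eq:rhs}
|\HH v_j|\leq r_j^{k+1}|x_n|^{\kappa-1}\leq\eps_jE_j|x_n|^{\kappa-1},\qquad|\HH A_j|\leq C\eps_jE_j|z|^{\kappa-1}\qquad\text{in }Q_2^+ .
\end{equation}
On a compact subset of $Q_1'\cap\{\varphi>0\}$, both $v_j$ and $A_j$ are eventually positive, so their normal derivatives vanish. On a compact subset of $Q_1'\cap\{\p_n\varphi<0\}$, both have eventually negative normal derivative, so they vanish. By interior estimates and reflection,
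\[
w_j:=(v_j-A_j)/E_j\to w\quad\text{locally uniformly in }Q_1\setminus L,
\]
where $|w|\leq1$ and $w$ solves the linearized problem \eqref{eq:linear}. Let $\beta_\nu(y,t)$ be its edge coefficients, as in Proposition \ref{prop:linear}. Let $Z\subset L\cap\overline{Q_\rho}$ be the Hausdorff limit of the rescaled sets $S_j\cap Q_{\rho r_j}(X_j)$.

\smallskip
\emph{(ii) Growth at anchored points.} Let $Y_j\to Y\in Z$ be rescaled points of $S_j$, and let $\sigma_j\leq1$ be the rescaled distances from \eqref{eq:anchor}. The free boundaries of $v_j$ accumulate only on $L$, so \eqref{eq:anchor} forces $\sigma_j\to0$. Choose $b_j\to0$ such that the edge of $\tilde A_j:=A_j(\cdot-b_je_{n-1})$ passes through $Y_j$, and put $\tilde E_j:=E_j+|b_j|$. We claim that, with $C$ independent of $j$,
\begin{equation}\label{eq:growth}
m_j(s):=s^{\frac12-\kappa}\sup_{Q_s(Y_j)}|v_j-\tilde A_j|\leq C\tilde E_j\qquad\text{for }s\in[\sigma_j,\tfrac12],\ s>0 .
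\end{equation}

By Lemma \ref{lem:compact} (ii) and the pinching, the function $\Phi$ at $Y_j$ tends to $\kappa$ uniformly on the rescaled range $[\sigma_j,1]$. In particular, if $\sigma_j=0$ and $j$ is large, the frequency at $Y_j$ exceeds $\kappa-\frac14$, and $m_j(s)\to0$ as $s\to0$. So in all cases $m_j$ attains its maximum at some $s_j>0$. Suppose that $m_j(s_j)/\tilde E_j\to\infty$. Since $|v_j-\tilde A_j|\leq C\tilde E_j$ in $Q_1$, we have $s_j\to0$. Define
\[
\hat v_j:=s_j^{-\kappa}v_j(Y_j+\DD_{s_j}\cdot),\qquad\hat A_j:=s_j^{-\kappa}\tilde A_j(Y_j+\DD_{s_j}\cdot),\qquad\hat w_j:=(\hat v_j-\hat A_j)/D_j,
\]
where $D_j:=s_j^{-1/2}m_j(s_j)\geq E_j$. Then $\hat A_j\to\varphi$ locally uniformly together with the gradient, and by the choice of $s_j$
\begin{equation}\label{eq:what}
\sup_{Q_1}|\hat w_j|=1,\qquad\sup_{Q_R}|\hat w_j|\leq R^{\kappa-\frac12}\quad\text{for }\frac{\sigma_j}{s_j}\leq R\leq\frac1{2s_j} .
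\end{equation}
By Lemma \ref{lem:compact} (ii), $\hat v_j=\lambda_j\hat u_j$, where $\lambda_j>0$ and $\hat u_j$ converges locally uniformly to a nonzero $\kappa$-homogeneous function.

Suppose first that $D_j$ is bounded away from zero. Then $\lambda_j/D_j$ is bounded by \eqref{eq:what}. Hence $\hat w_j$ converges locally uniformly to a $\kappa$-homogeneous function with supremum $1$ in $Q_1$. This contradicts \eqref{eq:what} for $R=2$.

Suppose next that $D_j\to0$. Then Lemma \ref{lem:compact} (iii) applies to $\hat v_j$. So its free boundary accumulates only on $L$, and \eqref{eq:anchor} forces $\sigma_j/s_j\to0$. By \eqref{eq:rhs}, $|\HH\hat w_j|\leq C_R\eps_js_j$ in $Q_R^+$. As in step (i), $\hat w_j$ converges away from $L$ to an entire solution $\hat w$ of \eqref{eq:linear}, and $|\hat w(X)|\leq\|X\|^{\kappa-1/2}$ everywhere. By Proposition \ref{prop:linear} (iii), $\hat w=0$. Thus $\hat w_j\to0$ in $L^1(Q_2)$, and \eqref{eq:mean} contradicts $\sup_{Q_1}|\hat w_j|=1$. This proves \eqref{eq:growth}.

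\smallskip
\emph{(iii) The low coefficients vanish on $Z$.} Let $E_j/\tilde E_j\to\lambda$ and $b_j/\tilde E_j\to\lambda'$, so that $\lambda+|\lambda'|=1$. Dividing \eqref{eq:growth} by $\tilde E_j$, we obtain in the limit
\[
|\lambda w+\lambda'\p_{n-1}\varphi|\leq C\|X-Y\|^{\kappa-\frac12}\quad\text{near }Y .
\]
Since $\p_{n-1}\varphi=\kappa\Ree(\omega z^{\kappa-1})$, Proposition \ref{prop:linear} (i) gives $\lambda\beta_{\kappa-1}(Y)+\kappa\lambda'=0$ and $\lambda\beta_\nu(Y)=0$ for $\nu\leq\kappa-2$. The first identity shows that $\lambda\neq0$. For the centers $Y_j=0$ we have $b_j=0$, so $\lambda'=0$. Therefore
\begin{equation}\label{eq:vanish}
\beta_\nu=0\ \text{on }Z\ \text{ for }\nu\leq\kappa-2,\qquad\beta_{\kappa-1}(0)=0 .
\end{equation}

\smallskip
\emph{(iv) Improvement of the profile.} In this step $C$ depends only on $n,M,k,\eta$. The compact subsets of $L\cap\overline{Q_1}$ which cannot be covered by $\Theta\eta^{1-n}$ cylinders of radius $\eta$ form a compact family. By (b), no nonzero polynomial of degree at most $M+k$ vanishes on a member of this family. By compactness, the coefficients of such a polynomial are bounded by $C$ times the supremum of its modulus on any member. The set $\DD_{1/\rho}Z$ belongs to the family.

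Let $q_\nu$ be the Taylor polynomial of $\beta_\nu$ at $0$ of degree $\kappa+k-\nu$. For $\nu\leq\kappa-2$, \eqref{eq:vanish} gives $|q_\nu|\leq C\rho^{\kappa+k+1-\nu}$ on $Z$. The same bound then holds for the coefficients of $q_\nu\circ\DD_\rho$, and so $|W_\nu[q_\nu]|\leq C\rho^{\kappa+k+1}$ in $Q_{2\rho}$. By Proposition \ref{prop:linear} (ii),
\[
|w-\bar w|\leq C\rho^{\kappa+k+1}\ \text{in }Q_{2\rho},\qquad\text{where}\quad\bar w:=\sum_{\nu=\kappa-1}^{\kappa+k}\Ree\big(\omega W_\nu[q_\nu]\big).
\]
Since $q_{\kappa-1}(0)=0$, the function $\bar w$ is the image of some $(\dot a,\dot O,\dot p)$, of norm at most $C$, under the differential in Lemma \ref{lem:profile} (iii). Put
\[
a_j':=a_j(1+E_j\dot a),\qquad O_j':=O_je^{E_j\dot O},\qquad p_j':=p_j+E_j\dot p .
\]
This determines $C_*$. By Lemma \ref{lem:profile} (ii), $\res(p_j')\leq C\eps_jE_j$. The solutions $A_j':=(1+E_j\dot a)A_{p_j'}\circ e^{-E_j\dot O}$ satisfy $(A_j'-A_j)/E_j\to\bar w$ uniformly. So $(v_j-A_j')/E_j\to w-\bar w$ in $L^1(Q_1)$, and \eqref{eq:mean} gives $\sup_{Q_\rho}|v_j-A_j'|\leq C\rho^{\kappa+k+1}E_j$ for large $j$. After rescaling,
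\[
\sup_{Q_1}\Big|\frac{u_{X_j,\rho r_j,O_j'}}{a_j'(\rho r_j)^\kappa}-A_{(p_j')_\rho}\Big|\leq C\rho^{k+1}E_j .
\]
Moreover $|(p_j')_\rho|\leq C\rho\eps_j$ and $\res((p_j')_\rho)+(\rho r_j)^{k+1}\leq C\rho^{k+1}\eps_jE_j$. We choose $\rho=\eta^J\leq\frac18$ with $C\rho\leq\frac12$. Then the conclusion holds for large $j$, a contradiction.
\end{proof}

\section{Consequences of the decay estimate}\label{sec:cons}
Let $\pi$ be the orthogonal projection from $\Pi$ onto $L$. Note that $\|\pi X\|\geq\|X\|-\dist(X,L)$, and that a cylinder of radius $s$ in $L$ has measure $c_ns^n$.

\subsection{The case $k=0$: measure of the free boundary}

\begin{prop}\label{prop:packing}
There is $C$ such that, for $0<r<1$, every $r$-separated subset of $\Gamma_0$ has at most $Cr^{-n}$ elements.
\end{prop}

\begin{proof}
\emph{(i) Induction on the frequency.} Take $k=0$ and $\eta$ with $16^n\Theta\eta\leq\frac12$. Let $C_*,\rho,\eps_*$ be given by Proposition \ref{prop:decay}. Choose $E_0\leq\eps_*$ with $96C_*E_0\leq\rho$ such that Lemma \ref{lem:flat} (ii) holds for $\delta=\rho/16$ with $E_0$ in place of $\eps$. Then choose $\eps\leq\rho E_0$ such that Lemma \ref{lem:flat} (i) holds for $\delta=E_0$. By Lemma \ref{lem:flat} (iii) there is $c\in(0,\eps^2/4)$ such that
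\begin{equation}\label{eq:cont}
\Phi_Z(\eps\sigma/2)\leq\Phi_Y(\eps\sigma)+\eps/2\qquad\text{if }Y,Z\in\Gamma_0,\ \sigma\leq c,\ \|Z-Y\|\leq c\sigma .
\end{equation}
For $M'\leq M$ and $r\leq c$, let $m(M',r)$ be the supremum of $(r/s)^n\#S$ over all $s\in[r,c]$ and all $r$-separated sets $S\subset\Gamma_0$ with
\[
\diam S<s,\qquad\Phi_Y(s/\eps)\leq M'\quad\text{for all }Y\in S .
\]
This number is finite. We claim that it is bounded independently of $r$. For $M'=M$ this proves the proposition, since $\Gamma_0$ is a finite union of sets of diameter less than $c$. The claim is trivial for $M'\leq1$, so we may assume it at the level $M'-\eps/2$. Write $m=m(M',r)$ and fix $S,s$ as above. It suffices to prove, with $C$ independent of $r,s,S$, that
\begin{equation}\label{eq:goal}
\#S\leq(m/2+C)(s/r)^n .
\end{equation}

\smallskip
\emph{(ii) Two counting bounds.} Let $S_1:=\{Y\in S:\Phi_Y(\eps s)\geq M'-\eps\}$. For $Y\in S_1$ let $\sigma_Y$ be the least $\sigma\in[r,s]$ with $\Phi_Y(\eps\sigma)\geq M'-\eps$. Then $Y$ is $\eps$-pinched on $[\sigma_Y,s]$. For $Y\in S\setminus S_1$ let $\sigma_Y:=s$. We have
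\begin{equation}\label{eq:count1}
\#\big(S\cap Q_{c\sigma_Y}(Y)\big)\leq C(\sigma_Y/r)^n\qquad\text{for all }Y\in S .
\end{equation}
Indeed, this set has diameter less than $s':=\eps^2\sigma_Y/2$. If $s'<r$, it is a single point. Otherwise $\sigma_Y>r$, so $\Phi_Y(\eps\sigma_Y)\leq M'-\eps$. By \eqref{eq:cont}, every point $Z$ of the set satisfies $\Phi_Z(s'/\eps)\leq M'-\eps/2$, and the induction hypothesis applies.

Next, if $S'\subset S$ is thin in $Q_\varrho(Y)$ and $\eta r\leq\varrho\leq s$, then
\begin{equation}\label{eq:count2}
\#\big(S'\cap Q_\varrho(Y)\big)\leq(8^{-n}m/2+C)(\varrho/r)^n .
\end{equation}
This is because each of the $\Theta\eta^{1-n}$ covering cylinders contains at most $\max\{1,m(2\eta\varrho/r)^n\}$ points of $S$.

By \eqref{eq:count1}, $\#(S\setminus S_1)\leq C(s/r)^n$. Pick $X\in S_1$, and note that $S_1\subset Q_s(X)$. If $S_1$ is thin in $Q_s(X)$, then \eqref{eq:count2} gives \eqref{eq:goal}. So assume that it is thick. By Lemma \ref{lem:flat} (i), after a rotation, there are $\kappa$ and $a$ such that $(a,\mathrm{Id},0)$ is an $E_0$-approximation at $(Y,s)$ for every $Y\in S_1$. Let $T$ be the set of those $Y\in S_1$ for which there is $Y'\in S$ with
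\begin{equation}\label{eq:tilt}
\|Y'-Y\|\geq\sigma_Y,\qquad\dist(Y'-Y,L)\geq\tfrac12\|Y'-Y\| .
\end{equation}

\smallskip
\emph{(iii) The points of $S_1\setminus T$.} Select $Y_1,Y_2,\dots\in S_1\setminus T$, each time taking a point with the largest $\sigma_i:=\sigma_{Y_i}$ among those not yet covered by the cylinders $Q_{c\sigma_l}(Y_l)$, $l<i$. Then $\|Y_i-Y_l\|\geq c\max\{\sigma_i,\sigma_l\}$ for $i\neq l$. Suppose that the cylinders in $L$ of radii $c\sigma_i/4$ and $c\sigma_l/4$ about $\pi Y_i$ and $\pi Y_l$ meet. Then $\dist(Y_i-Y_l,L)\geq\frac12\|Y_i-Y_l\|$. As neither point is in $T$, this implies $\|Y_i-Y_l\|<\min\{\sigma_i,\sigma_l\}$. For fixed $i$, all such $Y_l$ lie in $Q_{\sigma_i}(Y_i)$ and have $\sigma_l>c\sigma_i$, so they are $c^2\sigma_i$-separated and their number is bounded. The projected cylinders therefore have bounded overlap, and $\sum\sigma_i^n\leq Cs^n$. By \eqref{eq:count1}, $\#(S_1\setminus T)\leq C(s/r)^n$.

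\smallskip
\emph{(iv) The points of $T$.} For $Y\in T$, let $\varrho_Y$ be the largest of the numbers $\eta^is$, $i\geq0$, for which $T$ is thin in $Q_{\eta^is}(Y)$. A single point is thin, so $\varrho_Y\geq\eta r$. Put $R_j:=\rho^js$. We claim the following for $j=0$ and for all $j$ with $R_j>\varrho_Y$: the point $Y$ is $E_0$-pinched at $R_j$, and there is a $2^{-j}E_0$-approximation $(a_j,O_j,0)$ at $(Y,R_j)$ with $|O_j-\mathrm{Id}|\leq2(1-2^{-j})C_*E_0$. By Lemma \ref{lem:flat} (ii) and the choice of $E_0$, the claim for $j$ implies
\begin{equation}\label{eq:slab}
\dist(Z-Y,L)\leq R_{j+1}/8\qquad\text{for all }Z\in\Gamma\cap Q_{3R_j}(Y).
\end{equation}

The claim holds for $j=0$. Assume it up to $j$, and let $R_{j+1}>\varrho_Y$, so that $T$ is thick in $Q_{R_{j+1}}(Y)$. Take $Z\in T\cap Q_{R_{j+1}}(Y)$, let $Z'$ be as in \eqref{eq:tilt}, and put $\sigma:=\|Z'-Z\|<s$. If $\sigma>R_j$, choose $i<j$ with $R_{i+1}<\sigma\leq R_i$. Then $Z,Z'\in Q_{3R_i}(Y)$, and \eqref{eq:slab} gives $\dist(Z'-Z,L)<\sigma/4$, contrary to \eqref{eq:tilt}. Hence $\sigma_Z\leq\sigma\leq R_j$. Since $|O_j-\mathrm{Id}|\leq\frac14$, the point $Z$ is $(R_j,O_j)$-anchored. This applies in particular to $Z=Y$, which is thus $\eps$-pinched at $R_j$, and so $E_0$-pinched at $R_{j+1}$. Proposition \ref{prop:decay} now gives the claim for $j+1$.

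Let $Z\in S$ with $\|Z-Y\|\geq\varrho_Y$. Applying \eqref{eq:slab} with $R_{j+1}\leq\|Z-Y\|<R_j$, we obtain
\begin{equation}\label{eq:cone}
\|\pi Z-\pi Y\|\geq\tfrac12\|Z-Y\| .
\end{equation}
As in step (iii), select points $Y_i\in T$ in order of decreasing $\varrho_i:=\varrho_{Y_i}$, so that the cylinders $Q_{\varrho_i}(Y_i)$ cover $T$ and $\|Y_i-Y_l\|\geq\max\{\varrho_i,\varrho_l\}$. By \eqref{eq:cone}, the cylinders in $L$ of radii $\varrho_i/4$ about $\pi Y_i$ are disjoint. They lie in a cylinder of radius $2s$, so $\sum\varrho_i^n\leq8^ns^n$. Summing \eqref{eq:count2} gives $\#T\leq(m/2+C)(s/r)^n$. This proves \eqref{eq:goal}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:measure}]
Cover $K$ by finitely many sets $\Gamma_0$. By Proposition \ref{prop:packing}, $K$ is covered by $Cr^{-n}$ cylinders of radius $r$. This gives the volume bound and $\mathcal P^n(K)<\infty$. If $n_r(t)$ of these cylinders meet the slice at time $t$, then $\int n_r(t)r^{n-2}dt\leq C$, and Fatou's lemma gives the bound for the slices. The remaining assertions are Corollary \ref{cor:open}.
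\end{proof}

\subsection{The case of large $k$: expansions and smooth covering}
We say that a point $X$ of frequency $\kappa\in\KK$ has an \emph{expansion of order $\ell$ with constant $C$} if \eqref{eq:expansion} holds with error at most $C\|Y\|^{\kappa+\ell}$ for $\|Y\|\leq1/C$, the degrees and coefficients of $g$ and $P$ are bounded by $C$, and $P(0)\geq1/C$. We write $\mathcal P^s_\infty$ for the parabolic Hausdorff content.

\begin{prop}\label{prop:expansion}
Given $\kappa\in\KK$, $\theta\in(0,\frac12)$ and an integer $\ell\geq1$, there is $\eps>0$ with the following property. Let $S\subset\Gamma_0$ consist of points of frequency $\kappa$, and suppose that $\Phi_X(\bar r)\leq\kappa+\eps$ on $S$ for some $\bar r\in(0,r_0]$. Then for every $\delta>0$ there are $C$ and $S'\subset S$ such that $\mathcal P^{n-1+6\theta}_\infty(S\setminus S')\leq\delta$, and every $X\in S'$ has an expansion of order $\ell$ with constant $C$.
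\end{prop}

\begin{proof}
Choose $k$ with $\theta k\geq\kappa+\ell+1$. Then choose $\eta$ with $2C_n\Theta\leq\eta^{-\theta}$, where $C_n$ is the dimensional constant in step (i). Let $C_*$, $\rho=\eta^J$, $\eps_*$ be given by Proposition \ref{prop:decay}, and put $E_0:=\rho^k\eps_*$. Choose $\eps\leq E_0$ such that Lemma \ref{lem:flat} (i) holds with $E_0$ in place of $\delta$. Let $s_i:=\eta^i\min\{\eps^2,\eps\bar r\}$. All points of $S$ are $\eps$-pinched on $[0,s_0]$. So they are $(r,O)$-anchored for all $r\leq s_0$ and all $O$.

\smallskip
\emph{(i) Points with few thick scales.} Call $i$ thick for $X\in S$ if $S$ is thick in $Q_{s_i}(X)$. Let $G_X(i)$ be the number of thick indices less than $i$. Consider the points with a prescribed pattern of thick and thin indices below $i$. A set of such points with diameter less than $s_l$, where $l<i$, splits into sets of diameter less than $s_{l+1}$. At most $C_n\Theta\eta^{1-n}$ of them are needed if $l$ is thin, and at most $C_n\eta^{-1-n}$ if $l$ is thick. There are $2^i$ patterns. So $\{X\in S:G_X(i)<2\theta i\}$ is covered by
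\[
C(2C_n\Theta)^i\eta^{-(n-1+4\theta)i}\leq C\eta^{-(n-1+5\theta)i}
\]
sets of diameter less than $s_i$, and its $\mathcal P_\infty^{n-1+6\theta}$ content is at most $C\eta^{\theta i}$. Hence for large $i_*$ the set
\[
S':=\{X\in S:\ G_X(i)\geq2\theta i\ \text{ for all }i\geq i_*\}
\]
satisfies the content bound. In the rest of the proof $X\in S'$, and constants do not depend on $X$.

\smallskip
\emph{(ii) Iteration.} The function $G_X(i)-\theta i$ attains its minimum at some $i_0<i_*$. Then each interval $[i_0,i)$ contains at least $\theta(i-i_0)$ thick indices; in particular $i_0$ is thick. Let $i_{j+1}$ be the first thick index with $i_{j+1}\geq i_j+J$, and put $R_j:=s_{i_j}$. The interval $[i_0,i_j)$ contains at most $jJ$ thick indices, so $\rho^j\leq(R_j/R_0)^\theta$. Therefore
\[
E_j:=\rho^{kj}(R_0/R_j)^\kappa E_0\leq(R_j/R_0)^{\ell+1}E_0 .
\]
Lemma \ref{lem:flat} (i) provides an $E_0$-approximation $(a_0,O_0,0)$ at $(X,R_0)$. Its degree is $\kappa$, because distinct elements of $\KK$ differ by at least $\frac12$. Since $i_0<i_*$, the numbers $R_0$ and $a_0$ are bounded above and away from zero.

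Suppose that $(a_j,O_j,p_j)$ is an $E_j$-approximation at $(X,R_j)$. By \eqref{eq:trivial},
\begin{equation}\label{eq:between}
\big(a_j,O_j,(p_j)_{r/R_j}\big)\ \text{is a $\rho^{-k}E_{j+1}$-approximation at $(X,r)$ for }R_{j+1}\leq r\leq R_j .
\end{equation}
We have $\rho^{-k}E_{j+1}\leq\eps_*$. So Proposition \ref{prop:decay} applies with $r=R_{j+1}/\rho$. It gives an $E_{j+1}$-approximation $(a_{j+1},O_{j+1},p_{j+1})$ at $(X,R_{j+1})$ with
\begin{equation}\label{eq:cauchy}
|a_{j+1}/a_j-1|+|O_{j+1}-O_j|+\big|p_{j+1}-(p_j)_{R_{j+1}/R_j}\big|\leq\tfrac18(R_{j+1}/R_0)^{\ell+1}.
\end{equation}

\smallskip
\emph{(iii) Convergence.} Let $R_{j+1}\leq r\leq R_j$. By \eqref{eq:cauchy}, $a_j\to a\in[1/C,C]$ and $O_j\to O$, with $|a_j-a|+|O_j-O|\leq Cr^\ell$. Fix a monomial of weight $m$, and let $b_jR_j^m$ be its coefficient in $p_j$. Then $b_0=0$ and $|b_{j+1}-b_j|\leq CR_{j+1}^{\ell+1-m}$. If $m\leq\ell$, then $b_j$ has a limit $b$ with $|b|\leq C$ and $|b_j-b|\leq Cr^{\ell-m}$. If $m>\ell$, we put $b:=0$, and again $|b_j-b|\leq CR_j^{\ell-m}\leq Cr^{\ell-m}$. Let $p\in\mathcal V$ have the coefficients $b$. Then $|(p_j)_{r/R_j}-p_r|\leq Cr^\ell$. By \eqref{eq:between} and Lemma \ref{lem:profile} (iii),
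\[
\sup_{Q_1}\Big|\frac{u_{X,r,O}}{ar^\kappa}-A_{p_r}\Big|\leq Cr^\ell\qquad\text{for }r\leq1/C .
\]
By Lemma \ref{lem:profile} (i), $ar^\kappa A_{p_r}\circ\DD_{1/r}$ is a profile which does not depend on $r$. This is the required expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:smooth}]
Countably many sets $\Gamma_0$ cover $\Gf$, so it suffices to treat one of them.

\smallskip
\emph{(i) Frequencies outside $\KK$.} Fix $\theta$, take $k=0$, and choose $\eta$ with $2C_n\Theta\leq\eta^{-\theta}$. Given $\delta>0$, let $\eps\leq\delta$ be as in Lemma \ref{lem:flat} (i). By that lemma, for each $\bar r$ the set
\[
\{X\in\Gamma_0:\ \dist(\kappa(X),\KK)>2\delta,\ \Phi_X(\bar r)\leq\kappa(X)+\eps\}
\]
is thin in all sufficiently small cylinders centered at its points. By step (i) of the previous proof it is $\mathcal P^{n-1+6\theta}$-null. Taking countable unions and letting $\theta\to0$, we find $\dim_{\mathcal P}\{\kappa(X)\notin\KK\}\leq n-1$.

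\smallskip
\emph{(ii) Uniform expansions.} Fix $\kappa\in\KK$ and let $\Gamma^\kappa:=\{X\in\Gamma_0:\kappa(X)=\kappa\}$. Call $S\subset\Gamma^\kappa$ \emph{uniform} if there are constants $C_\ell$ such that, for every $\ell$, all points of $S$ have an expansion of order $\ell$ with constant $C_\ell$.

Fix $\theta$. Apply Proposition \ref{prop:expansion} with $\ell=1$, along sequences $\bar r\to0$ and $\delta\to0$. We find that, up to a $\mathcal P^{n-1+6\theta}$-null set, $\Gamma^\kappa$ is a countable union of sets $S$ on each of which an expansion of order $1$ holds with a fixed constant. On such a set $h_X(r)=P(0)\|\varphi_\kappa\|_\mu r^\kappa(1+\OO(r))$ uniformly, so $\Phi_X(r)\to\kappa$ uniformly by \eqref{eq:index}. Hence Proposition \ref{prop:expansion} applies to $S$ for every $\ell$. We use it with $2^{-\ell}\delta$ in place of $\delta$ and intersect the resulting sets. This gives a uniform subset of $S$ whose complement has content at most $\delta$.

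Letting $\delta\to0$ and $\theta\to0$ along sequences, we obtain countably many uniform sets which cover $\Gamma^\kappa$ up to a set of dimension at most $n-1$. We define $\Sigma$ as the complement of all these uniform sets, for all $\kappa\in\KK$. This proves part (i) of the theorem.

\smallskip
\emph{(iii) Smooth covering.} Let $S$ be uniform, and let $A^{X,\ell}$ be the profile of order $\ell$ at $X\in S$, written in the original coordinates. Its leading term is the blow-up at $X$. So the spatial normal line to its edge at $X$ does not depend on $\ell$. After splitting $S$ into finitely many parts and rotating, we may assume that these lines make an angle less than $\frac1{100}$ with $e_{n-1}$. Then, in a neighborhood of $X$ whose size depends only on $\ell$, the edge is a graph $x_{n-1}=g^{X,\ell}(y,t)$, and each derivative of $g^{X,\ell}$ is bounded uniformly in $X$. In such a neighborhood $A=A^{X,\ell}$ satisfies
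\[
|A|\leq C|z|^\kappa,\qquad|\nabla A|\geq c|z|^{\kappa-1},\qquad|D^2A|\leq C|z|^{\kappa-2}\qquad\text{for }x_n>0 .
\]

Let $A'$ be another of these profiles, and let $Y$ be a point on its edge at which the variable $z$ of $A$ has modulus $D>0$. For small $\lambda$ we get $\sup_{Q_{\lambda D}(Y)}|A|\geq c\lambda D^\kappa$ and $\sup_{Q_{\lambda D}(Y)}|A'|\leq C\lambda^\kappa D^\kappa$. Since $\kappa>1$, fixing $\lambda$ small gives
\begin{equation}\label{eq:edges}
D^\kappa\leq C\sup_{Q_D(Y)}|A-A'| .
\end{equation}
Now let $X,X'\in S$ and $\ell'\geq\ell$, and let $r\geq\|X-X'\|$ be small in terms of $\ell,\ell'$. Both profiles approximate $u$, so $|A^{X,\ell}-A^{X',\ell'}|\leq Cr^{\kappa+\ell}$ in $Q_{20r}(X)$. Let $m\leq\ell/\kappa$ be an integer. By \eqref{eq:edges}, $|g^{X,\ell}-g^{X',\ell'}|\leq Cr^m$ on $L\cap Q_{2r}(\pi X)$. Taylor's formula and the equivalence of norms on polynomials then give, for each derivative $\p$ of order $i<m$,
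\begin{equation}\label{eq:whitney}
|\p g^{X,\ell}-\p g^{X',\ell'}|\leq Cr^{m-i}\quad\text{on }L\cap Q_{2r}(\pi X).
\end{equation}
Taking $X'=X$ and $r\to0$, we see that $\p g^{X,\ell}(\pi X)$ is independent of $\ell$ for large $\ell$. This defines a jet of infinite order at $\pi X$. Next take $\ell'=\ell$ and $r=\|X-X'\|$. The case $m=2$, $i=0$ shows that $\|\pi X-\pi X'\|\geq r/2$ for small $r$. After splitting $S$ into finitely many parts of small diameter, $\pi$ is thus injective on each part, and $r^2\leq4|\pi X-\pi X'|$ in the Euclidean norm. Since $m$ is arbitrary, \eqref{eq:whitney} shows that the jets satisfy Whitney's compatibility conditions of every order. These hold uniformly on the projection of each part, and hence on its closure. By Whitney's extension theorem \cite{Whi}, each part lies in the graph of a $C^\infty$ function.
\end{proof}

\section{Perturbation of the data}\label{sec:pert}
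As in \cite{FR,FRS}, we regard the parameter $\lambda$ as a function of the position of a degenerate point. The expansions show that this function is H\"older continuous with arbitrarily large exponent.

\begin{proof}[Proof of Theorem \ref{thm:generic}]
We subtract the same function $\Psi$ from all $u_\lambda$. Let $\mathcal B$ be the set of pairs $(X,\lambda)$ such that either $X\in\Gamma_\infty(u_\lambda)$, or $X\in\Gf(u_\lambda)\setminus\Sigma(u_\lambda)$ and $\kappa(X)\geq2$. By Theorem \ref{thm:smooth}, it suffices to show that the projection of $\mathcal B$ to the $\lambda$-axis has dimension zero.

Fix $\ell$ and split $\mathcal B$ into countably many parts of two kinds. On a part of the first kind, $|u_\lambda|\leq C\|\cdot-X\|^{\ell+1}$ in $Q_{1/C}(X)$, with $C$ fixed. On a part of the second kind, $u_\lambda$ has at $X$ an expansion of order $\ell$, with $\kappa\geq2$ and the constant fixed. Let $(X,\lambda)$ and $(X',\lambda')$ lie in the same part, with $\lambda<\lambda'$, and let $r\geq\|X-X'\|$ be small and positive. We claim that
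\begin{equation}\label{eq:holder}
\lambda'-\lambda\leq Cr^{\ell/2}.
\end{equation}
Since $\dim_{\mathcal P}\Pi=n+1$, this bounds the dimension of the projection by $2(n+1)/\ell$, and the theorem follows as $\ell\to\infty$.

For parts of the first kind, evaluate \eqref{eq:family} at $X+re_n$. For parts of the second kind, let $A,A'$ be the two profiles and put $s:=r^{1+\ell/\kappa}$. By \eqref{eq:family}, for each fixed $R$ and small $r$,
\begin{equation}\label{eq:order}
A'-A\geq c(\lambda'-\lambda)|x_n|-C_Rs^\kappa\quad\text{in }Q_{Rr}(X).
\end{equation}
Let $D\leq Cr$ be the distance from $X$ to the edge of $A'$ within the time slice of $X$. We show that $D\leq Cs$. Otherwise there is a sequence of such configurations with $r\to0$ and $D/s\to\infty$. Rescale about $X$ by the factor $D$ and divide by $D^\kappa$. In suitably rotated coordinates, \eqref{eq:order} becomes in the limit
\[
a'\varphi_\kappa(x-be_{n-1})\geq a\varphi_\kappa(Ox)\quad\text{in }\R^n,\qquad a,a'>0,\quad|b|=1 .
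\]
Blowing down gives $a'\varphi_\kappa\geq a\varphi_\kappa\circ O$. The difference is harmonic in $\{x_n>0\}$ and homogeneous of degree greater than $1$, so it vanishes by Hopf's lemma. Thus $\varphi_\kappa(\cdot-be_{n-1})\geq\varphi_\kappa$. Blowing down once more, we see that $\p_{n-1}\varphi_\kappa=\kappa\Ree(\omega z^{\kappa-1})$ does not change sign. This is false for every $\kappa\in\KK$ with $\kappa\geq2$.

So $D\leq Cs$, and therefore $|A|+|A'|\leq Cs^\kappa$ at $X+se_n$. Evaluating \eqref{eq:order} at this point gives $\lambda'-\lambda\leq Cs^{\kappa-1}\leq Cr^{\ell/2}$, which is \eqref{eq:holder}.
\end{proof}

\appendix
\section{The linearized problem}
Fix $\kappa\in\KK$. The linearization at $\varphi_\kappa$ is
\begin{equation}\label{eq:linear}
\HH w=0\ \text{ in }\{x_n>0\},\qquad\p_nw=0\ \text{ on }\Pi\cap\{\varphi_\kappa>0\},\qquad w=0\ \text{ on }\Pi\cap\{\p_n\varphi_\kappa<0\}.
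\end{equation}
We consider locally bounded solutions which are smooth up to $\Pi\setminus L$. Write $z=x_{n-1}+i|x_n|=\varrho e^{i\vartheta}$. Let $I$ be the set of nonnegative elements of $\kappa+\mathbb Z$, with $0$ removed if $\kappa$ is odd. The functions $\Ree(\omega e^{i\nu\vartheta})$, $\nu\in I$, are the eigenfunctions of $-\p_\vartheta^2$ on $(0,\pi)$ with the boundary conditions of \eqref{eq:linear}. So we can expand
\[
w=\sum_{\nu\in I}w_\nu(y,\varrho,t)\Ree(\omega z^\nu).
\]

\begin{prop}\label{prop:linear}
Let $w$ solve \eqref{eq:linear} in $Q_1$, with $|w|\leq1$.
\begin{itemize}
\item[(i)] The \emph{edge coefficients} $\beta_\nu(y,t):=\lim_{\varrho\to0}w_\nu(y,\varrho,t)$ exist and are smooth. Their derivatives of order $i$ are bounded in $L\cap Q_{1/2}$ by $C(n,\nu,i)$. If $|w|\leq C\|X-Y\|^\lambda$ near $Y\in L$, then $\beta_\nu(Y)=0$ for all $\nu<\lambda$.
\item[(ii)] Let $m\in I$, and let $q_\nu$ be the Taylor polynomial of $\beta_\nu$ at $0$ of degree $m-\nu$. With $W_\nu$ as in \eqref{eq:W},
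\[
\Big|w-\sum_{\nu\leq m}\Ree\big(\omega W_\nu[q_\nu]\big)\Big|\leq C(n,m)\|X\|^{m+1}\quad\text{in }Q_{1/4}.
\]
\item[(iii)] An entire solution with $|w(X)|\leq\|X\|^\lambda$ for all $X$, where $0<\lambda\notin\kappa+\mathbb Z$, vanishes identically.
\end{itemize}
\end{prop}

\begin{proof}
Let $\mathcal L:=\p_t-\Delta_y-\p_\varrho^2-\varrho^{-1}\p_\varrho$. Since $2+2\nu$ is an integer, we may regard $\varrho$ as the radial variable of $\R^{2+2\nu}$. Then
\[
(\mathcal L+\nu^2\varrho^{-2})(\varrho^\nu V)=\varrho^\nu\HH_\nu V,
\]
where $\HH_\nu$ is the heat operator of $\R^{n-2}\times\R^{2+2\nu}\times\R$. Suppose that $|V|\leq C\varrho^{-\nu}$ and that $V$ is caloric, or subcaloric, for $\varrho>0$. Then the same holds across $\{\varrho=0\}$. Indeed, for $\nu>0$ a cut-off at $\varrho\sim\eps$ produces an error $\OO(\eps^{-2}\eps^{-\nu}\eps^{2+2\nu})=\OO(\eps^\nu)$, and for $\nu=0$ a logarithmic cut-off produces an error $\OO(1/|\log\eps|)$. Moreover, the $L^1$ norm of $V$ in the unit cylinder is bounded.

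(i) This applies to $V=w_\nu$. So $w_\nu$ is smooth and satisfies the interior estimates for caloric functions. The last assertion follows from $\varrho^\nu|w_\nu|\leq C\sup_\vartheta|w|$.

(ii) The Taylor polynomial of $w_\nu$ of degree $m-\nu$ is a caloric polynomial in $(y,\varrho^2,t)$ with trace $q_\nu$ on $\{\varrho=0\}$. Hence it equals $z^{-\nu}W_\nu[q_\nu]$. It remains to bound the tail $\tilde w:=w-\sum_{\nu\leq m}w_\nu\Ree(\omega z^\nu)$. Its norm $\|\tilde w\|_\vartheta$ in $L^2(0,\pi)$ is bounded and continuous for $\varrho>0$. Where it is positive, it satisfies
\[
\mathcal L\|\tilde w\|_\vartheta\leq\frac{\langle\tilde w,\varrho^{-2}\p_\vartheta^2\tilde w\rangle_\vartheta}{\|\tilde w\|_\vartheta}\leq-(m+1)^2\varrho^{-2}\|\tilde w\|_\vartheta .
\]
So $V:=\varrho^{-m-1}\|\tilde w\|_\vartheta$ is subcaloric for $\HH_{m+1}$, and hence bounded in $Q_{3/4}$. Interior estimates in cylinders of radius $\varrho/2$, after reflection, give $|\tilde w|\leq C\varrho^{m+1}$ in $Q_{1/4}$.

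(iii) By scaling, the entire caloric function $w_\nu$ is bounded by $CR^{\lambda-\nu}$ in the cylinder of radius $R$, for every $R>0$. Its derivatives of order $i$ at the origin are thus $\OO(R^{\lambda-\nu-i})$ for every $R$, and they vanish because $\lambda-\nu\notin\mathbb Z$. By its growth $w_\nu$ is a polynomial, so $w_\nu=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AU} A. Arkhipova and N. Uraltseva, \emph{Sharp estimates for solutions of a parabolic Signorini problem}, Math. Nachr. 177 (1996).

\bibitem{BSZ} A. Banerjee, M. Smit Vega Garcia and A. Zeller, \emph{Higher regularity of the free boundary in the parabolic Signorini problem}, Calc. Var. Partial Differential Equations 56 (2017).

\bibitem{Bre} H. Brezis, \emph{Op\'erateurs maximaux monotones et semi-groupes de contractions dans les espaces de Hilbert}, North-Holland, 1973.

\bibitem{CCT} M. Carducci, R. Colombo and C. Torres-Latorre, \emph{The singular set in the thin Stefan problem}, arXiv:2610.10751.

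\bibitem{DGPT} D. Danielli, N. Garofalo, A. Petrosyan and T. To, \emph{Optimal regularity and the free boundary in the parabolic Signorini problem}, Mem. Amer. Math. Soc. 249 (2017).

\bibitem{DS} D. De Silva and O. Savin, \emph{Boundary Harnack estimates in slit domains and applications to thin free boundary problems}, Rev. Mat. Iberoam. 32 (2016).

\bibitem{EFV} L. Escauriaza, F. J. Fern\'andez and S. Vessella, \emph{Doubling properties of caloric functions}, Appl. Anal. 85 (2006).

\bibitem{FR} X. Fern\'andez-Real and X. Ros-Oton, \emph{Free boundary regularity for almost every solution to the Signorini problem}, Arch. Ration. Mech. Anal. 240 (2021).

\bibitem{FRS} A. Figalli, X. Ros-Oton and J. Serra, \emph{The singular set in the Stefan problem}, J. Amer. Math. Soc. 37 (2024).

\bibitem{FoS} M. Focardi and E. Spadaro, \emph{On the measure and the structure of the free boundary of the lower dimensional obstacle problem}, Arch. Ration. Mech. Anal. 230 (2018).

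\bibitem{FoS2} M. Focardi and E. Spadaro, \emph{The local structure of the free boundary in the fractional obstacle problem}, Adv. Calc. Var. 15 (2022).

\bibitem{FrS} F. Franceschini and J. Serra, \emph{Free boundary partial regularity in the thin obstacle problem}, Comm. Pure Appl. Math. 77 (2024); arXiv:2112.11104.

\bibitem{FZ} F. Franceschini and W. Zato\'n, \emph{$C^\infty$ partial regularity of the singular set in the obstacle problem}, arXiv:2102.00923.

\bibitem{HKM} M. Hallgren, R. Koirala and Z. Ma, \emph{Structure theory of parabolic nodal and singular sets}, arXiv:2511.11570.

\bibitem{KW} B. Krummel and N. Wickramasekera, \emph{Fine properties of branch point singularities: two-valued harmonic functions}, preprint, 2013.

\bibitem{NV} A. Naber and D. Valtorta, \emph{Rectifiable-Reifenberg and the regularity of stationary and minimizing harmonic maps}, Ann. of Math. 185 (2017).

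\bibitem{PZ} A. Petrosyan and A. Zeller, \emph{Boundedness and continuity of the time derivative in the parabolic Signorini problem}, Math. Res. Lett. 26 (2019).

\bibitem{Poon} C.-C. Poon, \emph{Unique continuation for parabolic equations}, Comm. Partial Differential Equations 21 (1996).

\bibitem{Shi} W. Shi, \emph{An epiperimetric inequality approach to the parabolic Signorini problem}, Discrete Contin. Dyn. Syst. 40 (2020).

\bibitem{Sim} L. Simon, \emph{Cylindrical tangent cones and the singular set of minimal submanifolds}, J. Differential Geom. 38 (1993).

\bibitem{Whi} H. Whitney, \emph{Analytic extensions of differentiable functions defined in closed sets}, Trans. Amer. Math. Soc. 36 (1934).

\bibitem{Won} R. Wongkew, \emph{Volumes of tubular neighbourhoods of real algebraic varieties}, Pacific J. Math. 159 (1993).

\end{thebibliography}

\end{document}
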